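\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\brk}{\underline{\mathbf{rk}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\MM}{M_{\langle 3\rangle}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Slip}{\mathrm{Slip}}

\title{The border rank of $3\times 3$ matrix multiplication is at least $18$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $3\times 3$ matrix multiplication tensor has border rank at least $18$ over the complex numbers. The previous bound, $17$, was obtained by Conner, Harper and Landsberg in 2019. Our proof uses border apolarity and needs no computer. The Hilbert function tests and the square test of Ma\'ndziuk force a candidate ideal for border rank $17$ to have one particular form. We exclude this form by a new necessary condition for an ideal to be a limit of ideals of points. The condition is expressed in terms of the Clifford algebras of the quadrics in the ideal.
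\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to improve the lower bound on the border rank of the $3\times3$ matrix multiplication tensor $\MM\in\CC^9\otimes\CC^9\otimes\CC^9$. The border rank $\brk(T)$ of a tensor $T$ is the least $r$ such that $T$ is a limit of sums of $r$ rank one tensors. The border ranks of the matrix multiplication tensors determine the exponent of matrix multiplication, see \cite[Chapter~15]{BCS}. For $2\times 2$ matrices the border rank is $7$ \cite{Str69,Lan06}, so $\MM$ is the smallest open square case.

Smirnov \cite{Smi13} showed that $\brk(\MM)\le 20$. The successive lower bounds were $14$ by Strassen \cite{Str83}, $15$ by Landsberg and Ottaviani \cite{LO15}, $16$ by Landsberg and Micha\l{}ek \cite{LM17}, and $17$ by Conner, Harper and Landsberg \cite{CHL}. The last of these is a computer calculation based on the border apolarity of Buczy\'nska and Buczy\'nski \cite{BB}.

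Border apolarity attaches to a tensor of border rank at most $r$ an ideal that has the Hilbert function of $r$ general points and is a limit of ideals of points. Only the Hilbert function is used in \cite{CHL}. Ma\'ndziuk \cite{Man26} gave practical tests of the limit condition, which he calls the topological condition. With one of them, the square test, he found a second proof of $\brk(\MM)\ge17$. That proof is our starting point.

\subsection{Results}

\begin{theorem}[Theorem~\ref{thm:main}]
$\brk(\MM)\ge 18$.
\end{theorem}

Thus $\brk(\MM)$ is $18$, $19$ or $20$. We do not decide between these values. By a theorem of Lovitz \cite[Theorem~1.2]{Lov26}, no linear flattening proves a bound larger than $17$ for any tensor in $\CC^9\otimes\CC^9\otimes\CC^9$.

\subsection{Overview of the method}

Suppose that $\brk(\MM)\le17$ and let $I$ be a Borel fixed ideal provided by border apolarity. Each of its parts of degrees $110$, $011$ and $101$ is described by a $3\times3$ array of spaces of matrices.

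In Section~\ref{s:110} we express the $(210)$ test and the square test as sums of local terms attached to this array. This restricts the possible arrays. In Section~\ref{s:111} we bound the outcome of the $(111)$ test by counting the faces of a simplicial complex on six vertices. The count avoids any enumeration of triples, and it determines two of the three arrays completely. In Section~\ref{s:final} we exclude what remains using the degree $200$ part of $I$.

\subsection{Description of the new necessary condition}

If a quadric $q$ vanishes at a vector $a$, then $a^2=0$ in the Clifford algebra of $q$. Multiplication by $a$ therefore has at most half of the full rank. Applying this to the points of a rank decomposition and passing to the limit, we obtain a rank inequality for every quadric $q\in I_{200}$. We call it the \emph{Clifford test} (Proposition~\ref{prop:clifford}).

For $q=0$ the Clifford algebra is the exterior algebra and the test is a sum of Koszul flattening inequalities \cite{LO15}. The linear matrices of half rank on a quadric are classical, being those that define spinor bundles \cite{Ott88}. What we add is the use of the quadrics of the limiting ideal. They are plentiful, since $I_{200}$ has dimension $28$ in our case, and they remove most of the kernel of the Koszul flattenings of $\MM$.

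\section{Background and notation}\label{s:notation}

\subsection{Border apolarity}

We work over $\CC$. Let $X=\PP A\times\PP B\times\PP C$, and let $S=\mathrm{Sym}(A^\vee\oplus B^\vee\oplus C^\vee)$ with its $\mathbb Z^3$-grading. For a homogeneous ideal $I$ we write $I_{ijk}^\perp\subseteq S^iA\otimes S^jB\otimes S^kC$ for the annihilator of $I_{ijk}$.

Consider the multigraded Hilbert scheme of ideals with $\dim I_{ijk}^\perp=\min\{r,\dim S_{ijk}\}$ for all $i,j,k$. The closure in this scheme of the set of saturated ideals of $r$ distinct points of $X$ is denoted $\Slip_{r,X}$.

\begin{theorem}[{\cite[Theorems~3.15 and~4.3]{BB}}]\label{thm:ba}
Let $T\in A\otimes B\otimes C$ be nonzero and let $\BB$ be a connected solvable group of automorphisms of $X$ fixing $[T]$. If $\brk(T)\le r$, then there is a $\BB$-fixed $[I]\in\Slip_{r,X}$ with $I\subseteq\mathrm{Ann}(T)$.
\end{theorem}

Until Section~\ref{s:final} we assume $\dim A=\dim B=\dim C=9$ and $r=17$. Put
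\[
E_1=I_{110}^\perp\subseteq A\otimes B,\qquad E_2=I_{011}^\perp\subseteq B\otimes C,\qquad E_3=I_{101}^\perp\subseteq C\otimes A.
\]
These spaces have dimension $17$ and contain $T(C^\vee)$, $T(A^\vee)$ and $T(B^\vee)$, respectively.

\subsection{Hilbert function tests and the square test}

Since $I$ is an ideal, each of the spaces
\begin{gather*}
(A\otimes E_1)\cap(S^2A\otimes B),\qquad (E_1\otimes B)\cap(A\otimes S^2B),\\
F=(E_1\otimes C)\cap(E_2\otimes A)\cap(E_3\otimes B)
\end{gather*}
has dimension at least $17$. These are the $(210)$, $(120)$ and $(111)$ \emph{tests} of \cite{CHL}.

Let $\Phi\colon E_1\otimes A\otimes B\to\Lambda^2A\otimes\Lambda^2B$ be the skew-symmetrization map. If $[I]\in\Slip_{17,X}$, then $I_{110}\cdot I_{110}$ has codimension at least $17\cdot17$ in $S_{220}$ \cite[Corollary~4.2]{Man26}. This codimension equals $\dim\ker\Phi-\binom{17}{2}$ \cite[Lemma~4.6]{Man26}. The source and target of $\Phi$ have dimensions $1377$ and $1296$, so
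\begin{equation}\label{eq:square}
\dim\operatorname{coker}\Phi\ge344.
\end{equation}
We refer to \eqref{eq:square} as the \emph{square test}. As noted in \cite{Man26}, it is closely related to the flattenings of Dole\v{z}\'alek and Micha\l{}ek \cite{DM26}. The same tests apply to $E_2$ and $E_3$.

\subsection{Borel fixed spaces}

Write
\[
\MM=\sum_{i,j,k=1}^3x_{ij}\otimes y_{jk}\otimes z_{ki}.
\]
Let $\BB\subseteq\mathrm{GL}_3^{\times3}$ be the Borel subgroup whose raising operators increase the first index or decrease the second index of a variable. The highest weight vectors are $x_{31},y_{31},z_{31}$. The tensor and the group $\BB$ are preserved by the cyclic permutation of $x,y,z$ and by the \emph{mirror symmetry}
\[
x_{ij}\leftrightarrow y_{4-j,4-i},\qquad z_{ij}\mapsto z_{4-j,4-i}.
\]

We use the description of fixed spaces from \cite{CHL}. A $\BB$-fixed space $E\supseteq\MM(C^\vee)$ has the form
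\[
E=\bigoplus_{s,t=1}^3\Big\{\sum_{i,j}g_{ij}\,x_{4-s,i}\otimes y_{jt}\ \Big|\ g\in\fg_{st}\Big\}.
\]
Here each $\fg_{st}\subseteq\mathfrak{gl}_3$ contains $\Id$ and is stable under conjugation by upper triangular matrices. Moreover $\fg_{st}\supseteq\fg_{s't'}$ whenever $s\le s'$ and $t\le t'$. We call $(s,t)$ a \emph{site}, in row $s$ and column $t$, and we call $\dim\fg_{st}-1$ its \emph{size}. If $\dim E=17$, then the sizes add up to $8$.

Let $\ee_{ij}$ be the matrix units. The stable subspaces of sizes one to four are spanned by $\Id$ and the following matrices.
\[
\begin{array}{c|l@{\qquad}c|l}
\text{type}&&\text{type}&\\\hline
1&\ee_{13}&3a&\ee_{13},\ee_{23},\ee_{33}\\
2a&\ee_{13},\ee_{23}&3b&\ee_{13},\ee_{12},\ee_{11}\\
2b&\ee_{13},\ee_{12}&3n&\ee_{13},\ee_{12},\ee_{23}\\
&&4h&\ee_{13},\ee_{12},\ee_{23},h
\end{array}
\]
Here $h$ is any nonscalar diagonal matrix. We write $4a,4b,4m$ for $h=\ee_{33},\ee_{11},\ee_{22}$, respectively. Type $0$ is $\langle\Id\rangle$ and type $5u$ is the space of upper triangular matrices. A stable subspace not contained in $5u$ contains $3n$ together with either $\ee_{21},\ee_{11}-\ee_{22}$ or $\ee_{32},\ee_{22}-\ee_{33}$.

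The mirror symmetry transposes the array and replaces each type $\tau$ by a type $\bar\tau$, exchanging the letters $a$ and $b$. We write an array column by column, omitting zeros, as in $(3b,2b,1\,|\,1,1)$. Its \emph{shape} is the array of sizes, in this example $321|11$.

\section{Restrictions on the degree \texorpdfstring{$110$}{110} part}\label{s:110}

In this section $E\supseteq\MM(C^\vee)$ is a $\BB$-fixed space of dimension $17$. We call $E$ \emph{exceptional} if its shape is $22|22$. We call it \emph{regular} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item $\fg_{11}$ contains a diagonal matrix outside $\langle\Id,\ee_{22}\rangle$. Equivalently, its type is not one of $1,2a,2b,3n,4m$.
\item The sites with $s=3$ or $t=3$ have total size at most one.
\item Up to mirror symmetry, the array is none of $(5u,2b,1)$, $(3a,1,1\,|\,2a,1)$ and $(3b,2b,1\,|\,1,1)$.
\end{enumerate}

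\begin{proposition}\label{prop:110}
If $E$ passes the $(210)$ test, the $(120)$ test and the square test, then it is regular or exceptional.
\end{proposition}

We first derive formulas for the tests.

\subsection{The $(210)$ test}

For types $\fg,\fg'$ let $m(\fg,\fg')$ be the dimension of the space of arrays $(\phi^{ik}_j)$ such that $(\phi^{ik}_j)_{i,j}\in\fg$ for all $k$ and $(\phi^{ik}_j)_{k,j}\in\fg'$ for all $i$. When $\fg'=\fg$, let $f(\fg)$ be the dimension of the subspace of arrays symmetric in $i,k$. Put
\[
P(\tau_1,\tau_2,\tau_3)=\sum_sf(\tau_s)+\sum_{s<s'}m(\tau_s,\tau_{s'}).
\]
Decomposing by the first indices of the $x$'s and the second index of $y$ gives
\begin{equation}\label{eq:210}
\dim\big((A\otimes E)\cap(S^2A\otimes B)\big)=\sum_tP(\fg_{1t},\fg_{2t},\fg_{3t}).
\end{equation}
By mirror symmetry, the space in the $(120)$ test has dimension $\sum_sP(\bar\fg_{s1},\bar\fg_{s2},\bar\fg_{s3})$.

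To compute $m$ and $f$ we decompose further into weight spaces. Let $c_j$ be the number of $i\ne j$ with $\ee_{ij}\in\fg$, and let $N_l=\{l\}\cup\{j\mid\ee_{lj}\in\fg\}$. Let $\mathfrak h\subseteq\CC^3$ be the diagonal part of $\fg$. Define $c'_j,N'_l,\mathfrak h'$ in the same way for $\fg'$. An entry $\phi^{ik}_j$ with $j\notin\{i,k\}$ is free if $\ee_{ij}\in\fg$ and $\ee_{kj}\in\fg'$, and is zero otherwise. The other entries form, for each $l$, two vectors $d_j=\phi^{jl}_j$ and $d'_j=\phi^{lj}_j$. Hence
\begin{align*}
m(\fg,\fg')&=\sum_jc_jc'_j+\sum_l\dim\{(d,d')\in\mathfrak h\times\mathfrak h'\mid d_l=d'_l,\ \operatorname{supp}d\subseteq N'_l,\ \operatorname{supp}d'\subseteq N_l\},\\
f(\fg)&=\sum_j\binom{c_j+1}{2}+\sum_l\dim\{d\in\mathfrak h\mid\operatorname{supp}d\subseteq N_l\}.
\end{align*}
These formulas give the following values, where the column $4h$ covers all remaining $h$.
\[
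\begin{array}{c|cccccccccccc}
\tau&0&1&2a&2b&3a&3b&3n&4m&4a&4b&4h&5u\\\hline
f(\tau)&0&1&3&3&6&4&5&7&8&7&7&10\\
m(\tau,0)&0&0&0&0&0&1&0&0&0&1&0&1\\
m(\tau,1)&&1&2&1&3&2&2&3&&&&
\end{array}
\]
Also $m(2b,2b)=3$ and $m(2a,2a)=m(3b,2b)=m(3n,2a)=m(3n,2b)=4$.

\subsection{The square test}

For a type $\tau$, let $\epsilon(\tau)$ be the dimension of the space of cubics in the ideal of $\CC[v_1,v_2,v_3]$ generated by
\[
v_iv_k\quad(\ee_{ij}\in\tau,\ i\ne j,\ k\ne j)\qquad\text{and}\qquad(h_j-h_k)v_jv_k\quad(h\in\tau\text{ diagonal}).
\]
Counting monomials gives
\[
\begin{array}{c|ccccccccc}
\tau&0&1&2a&2b&3a&3b&3n&4b&\text{other }4h\\\hline
\epsilon(\tau)&0&5&7&6&9&6&8&8&9
\end{array}
\]

For types $\sigma\supseteq\kappa$, let $Z(\sigma,\kappa)$ be the space of arrays $\psi(i,k;j,l)$, with indices in $\{1,2,3\}$, satisfying three conditions:
\begin{itemize}
\item the four contractions of one of $i,k$ with one of $j,l$ vanish;
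\item $\sum_{i,j}g_{ij}\psi(i,k;j,l)=0$ for all $g\in\sigma$ and all $k,l$;
\item $\sum_{k,j}g_{kj}\psi(i,k;j,l)=0$ for all $g\in\kappa$ and all $i,l$.
\end{itemize}
We will see that $\dim Z(0,0)=47$. Put $\delta(\sigma,\kappa)=47-\dim Z(\sigma,\kappa)$. This function is nondecreasing in both arguments, and $\delta(\bar\sigma,0)=\delta(\sigma,0)$.

\begin{lemma}\label{lem:square}
We have $\dim\operatorname{coker}\Phi\le603-\Delta_0-\Delta_1-\Delta_2$, where
\begin{gather*}
\Delta_0=\sum_{t<t'}\sum_{s<s'}\max\{\delta(\fg_{st},\fg_{s't}),\,\delta(\bar\fg_{st},\bar\fg_{st'})\},\\
\Delta_1=\sum_t\big(2\epsilon(\fg_{1t})+\epsilon(\fg_{2t})\big),\qquad
\Delta_2=\sum_s\big(2\epsilon(\bar\fg_{s1})+\epsilon(\bar\fg_{s2})\big).
\end{gather*}
In particular, $E$ fails the square test if $\Delta_0+\Delta_1+\Delta_2\ge260$.
\end{lemma}

\begin{proof}
Let $V=\CC^3$. The cokernel splits into blocks indexed by $s\le s'$ and $t\le t'$.

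If $s=s'$ and $t=t'$, the block is zero, because multiplication by $\Id$ maps $V\otimes V^\vee$ onto $\Lambda^2V\otimes\Lambda^2V^\vee$.

If $s<s'$ and $t=t'$, the block is a quotient of $V\otimes V\otimes\Lambda^2V^\vee\cong V^{\otimes3}$. The identity matrices at the two sites impose symmetry in the factors $1,3$ and in the factors $2,3$. This leaves $S^3V$. The remaining relations span the cubics in the definition of $\epsilon(\fg_{st})$, so the block has dimension $10-\epsilon(\fg_{st})$. The case $s=s'$, $t<t'$ is the mirror image.

If $s<s'$ and $t<t'$, the block is the quotient of $V\otimes V\otimes V^\vee\otimes V^\vee$ by the relations from four sites. Its dual is contained in $Z(\fg_{st},\fg_{s't})$, and the mirror image of this statement also holds.

The lemma follows since $18\cdot10+9\cdot47=603$.
\end{proof}

We compute $Z(\sigma,\kappa)$ by weight spaces. For a pair of distinct indices, let $m$ denote the third index.

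\smallskip
\noindent(i) \emph{Entries with $\{i,k\}\cap\{j,l\}=\emptyset$.} These are $\psi(i,i;j,j)$, $\psi(i,i;j,m)$ and $\psi(i,m;j,j)$ for the six pairs $i\ne j$. If $\ee_{ij}\in\sigma$, all three vanish. Otherwise they are free, except that the last one vanishes if $\ee_{mj}\in\kappa$.

\smallskip
\noindent(ii) \emph{The weight of $\ee_{pq}$, for $p\ne q$.} The contractions express all entries through
\[
P_1=\psi(p,p;p,q),\quad P_2=\psi(p,p;q,p),\quad Q_1=\psi(q,p;q,q),\quad Q_2=\psi(p,q;q,q).
\]
Indeed, $\psi(m,p;m,q)$, $\psi(m,p;q,m)$, $\psi(p,m;m,q)$ and $\psi(p,m;q,m)$ are the negatives of $P_1+Q_1$, $P_2+Q_1$, $P_1+Q_2$ and $P_2+Q_2$. The matrix units impose these conditions:
\[
\begin{array}{c|ccc}
&\ee_{pq}&\ee_{mq}&\ee_{pm}\\\hline
\text{in }\sigma&P_2=Q_2=0&P_2+Q_1=0&P_1+Q_2=0\\
\text{in }\kappa&P_2=Q_1=0&P_2+Q_2=0&P_1+Q_1=0
\end{array}
\]
A diagonal $h\in\sigma$ imposes $(h_p-h_m)P_1+(h_q-h_m)Q_1=0$.

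\smallskip
\noindent(iii) \emph{Weight zero.} The matrices $G_{ik}=\psi(i,k;i,k)$ and $H_{ik}=\psi(i,k;k,i)$ have the same diagonal and have zero row and column sums. Thus $G=\Sigma+\gamma\Omega$ and $H=\Sigma+\eta\Omega$. Here $\Sigma$ is symmetric with zero row sums, and $\Omega$ is skew-symmetric with $\Omega_{12}=\Omega_{23}=\Omega_{31}=1$. There are five parameters. For $i\ne k$, the matrix $\ee_{ik}$ imposes $H_{ik}=0$ if it lies in $\sigma$, and $G_{ki}=0$ if it lies in $\kappa$. A diagonal $h\in\sigma$ imposes $\sum_ih_iG_{ik}=0$ for all $k$.

\smallskip
We only need types $\kappa$ without nonscalar diagonal matrices, and for them these are all the conditions. The resulting dimensions are in Table~\ref{tab:delta}.

\begin{table}[ht]
\[
\begin{array}{cc|c|cccccc|c|c}
&&\text{(i)}&\multicolumn{6}{c|}{\text{(ii), with }pq\text{ equal to}}&\text{(iii)}&\\
\sigma&\kappa&&12&13&23&21&32&31&&\delta\\\hline
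0&0&18&4&4&4&4&4&4&5&0\\
1&0&15&3&2&3&4&4&4&4&8\\
1&1&14&2&1&2&4&4&4&3&13\\
2b&0&12&1&1&3&4&3&4&3&16\\
2a&1&12&2&1&1&3&4&4&2&18\\
2b&1&11&0&0&2&4&3&4&2&21\\
2b&2b&10&0&0&2&4&2&4&2&23\\
3b&1&11&0&0&1&3&2&3&1&26\\
3b&2b&10&0&0&1&3&1&3&1&28\\
3n&0&9&1&0&1&3&3&4&2&24\\
3n&1&9&0&0&1&3&3&4&1&26\\
3n&2b&8&0&0&1&3&2&4&1&28\\
4h&0&9&0&0&0&2&2&3&0&31\\
4b&1&9&0&0&0&2&2&3&0&31
\end{array}
\]
\caption{The weight spaces of $Z(\sigma,\kappa)$. Here $4h$ is any type of size four other than $4a$ and $4b$.}\label{tab:delta}
\end{table}

\subsection{Proof of Proposition~\ref{prop:110}}

Up to transposition, the shapes whose largest entry is at most $4$ are the following.
\begin{itemize}
\item Largest entry at most $2$: $22|22$, $222|2$, $222|1|1$, $221|2|1$, $222|11$, $221|21$, $221|111$, $211|211$, $221|11|1$, $211|111|1$, $111|111|11$.
\item Largest entry $3$: $332$, $33|2$, $331|1$, $322|1$, $321|2$, $311|3$, $33|11$, $32|21$, $321|1|1$, $321|11$, $311|21$, $311|111$, $311|11|1$.
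\item Largest entry $4$: $44$, $431$, $422$, $43|1$, $42|2$, $421|1$, $411|2$, $42|11$, $411|1|1$, $411|11$.
\end{itemize}
For (R1) we must exclude the first list apart from $22|22$, the second list when $\fg_{11}$ has type $3n$, and the third list when it has type $4m$. For (R2) we must also exclude all types of the shapes $332$, $322|1$, $321|1|1$, $311|111$, $311|11|1$, $422$ and $411|1|1$. For (R3) there are three more arrays.

Most of these fail the $(120)$ test. The next table bounds the contributions of the rows to that test. Each sum is at most $16$.
\[
\begin{array}{c|l|l}
\fg_{11}&\text{shapes}&\text{upper bound}\\\hline
\text{any}&222|2,\ \ 222|1|1,\ \ 211|211,\ \ 211|111|1,\ \ 322|1,\ \ 311|111&10+3+3\\
\text{any}&222|11,\ \ 221|111,\ \ 111|111|11,\ \ 332&6+6+3\\
\text{any}&422&9+3+3\\
2a&221|21,\ \ 221|11|1&9+5+1\\
2a&221|2|1&12+3+1\\
3a,\,3n&321|1|1,\ \ 311|21,\ \ 311|11|1&12+3+1\\
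3n&321|2&12+3+1\\
3n&331|1,\ \ 321|11&8+6+1\\
3n&33|11&8+8\\
4m&44,\ \ 431&7+7+1\\
4m&43|1&11+5\\
4m&421|1,\ \ 411|11&11+3+1\\
5u&521&12+3+1
\end{array}
\]
The shapes $221|2|1$ and $221|11|1$ with $\fg_{11}$ of type $2b$ fail the $(210)$ test, and so does $311|11|1$ with $\fg_{11}$ of type $3b$. In each case \eqref{eq:210} is at most $12+3+1$.

All the remaining arrays appear in the next table, which gives lower bounds for the quantities in Lemma~\ref{lem:square}. An entry $2$ stands for either type of size two. The three summands of $\Delta_0$ correspond to $(t,t')=(1,2),(1,3),(2,3)$.
\[
\begin{array}{l|c|c|c|c}
\text{array}&\Delta_0&\Delta_1&\Delta_2&\text{sum}\\\hline
(2b,2b,1\,|\,2b,1)&65+65+45&18+17&21+19+10&260\\
(3b,2b,1\,|\,1\,|\,1)&75+75+26&18+10+10&23+14+10&261\\
(3b,2b,1\,|\,1,1)&75+75+29&18+15&23+19+10&264\\
(3n,3n\,|\,2)&78+76+32&24+12&22+16&260\\
(3n,1,1\,|\,3n)&69+65+48&21+16&24+10+10&263\\
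(3n,2\,|\,2,1)&182&22+17&22+17&260\\
(4m,2\,|\,2)&78+78+32&24+12&24+12&260\\
(4m,1,1\,|\,2)&75+75+32&23+12&24+10+10&261\\
(4m,2\,|\,1,1)&78+78+29&24+15&23+17&264\\
(4h,1,1\,|\,1\,|\,1)&75+75+26&21+10+10&23+10+10&260
\end{array}
\]
In the last row we used mirror symmetry to assume that the type $4h$ is not $4a$. In the sixth row we used $\delta(3n,\kappa)+\delta(\bar\kappa,1)\ge46$ for both types $\kappa$ of size two. This gives $\Delta_0\ge2\cdot46+26+24+2\cdot16+8=182$. All these arrays fail the square test.\qed

\section{The \texorpdfstring{$(111)$}{(111)} test}\label{s:111}

Put $A_0=\langle x_{31},x_{32},x_{21},x_{22}\rangle$, $B_0=\langle y_{31},y_{32}\rangle$ and $C_0=\langle z_{31},z_{21}\rangle$.

\begin{proposition}\label{prop:111}
Suppose that each of $E_1,E_2,E_3$ is regular or exceptional and that $\dim F\ge17$. Then, after a cyclic permutation of the factors,
\begin{equation}\label{eq:special}
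E_1=\MM(C^\vee)\oplus(A_0\otimes B_0),\qquad E_3=\MM(B^\vee)\oplus(C_0\otimes A_0).
\end{equation}
\end{proposition}

\subsection{A simplicial complex}

Index the monomials of $A\otimes B\otimes C$ by six \emph{depths} $p_i,q_i\in\{1,2,3\}$, with $i\in\mathbb Z/3$, as follows:
\[
x_{4-q_3,\,p_1}\otimes y_{4-q_1,\,p_2}\otimes z_{4-q_2,\,p_3}.
\]
The $i$-th pair $(p_i,q_i)$ corresponds to the matrix unit $\ee_{p_i,4-q_i}$. We call the pair \emph{diagonal} if $p_i+q_i=4$. Fixing the other four depths in a tensor gives a matrix, which we call an $i$-th \emph{fiber}. Let $(\fg^i_{st})$ be the array of $E_i$. A tensor lies in $F$ if and only if, for each $i$, every $i$-th fiber lies in the corresponding space $\fg^i_{q_{i-1},p_{i+1}}$.

Call a monomial \emph{binary} if all its depths are at most two, and identify it with the set of positions having depth two. The binary monomials contained in $E_i$ form a simplicial complex $K_i$ whose vertices are among $q_{i-1},p_i,q_i,p_{i+1}$. We count the empty set as a face. Thus the faces of $K_i$ correspond to the matrices $\ee_{13},\ee_{12},\ee_{23},\ee_{22}$ present at the sites with $s,t\le2$. Write $|K_i|=8-n_i$.

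Let $K$ consist of the sets of positions whose intersection with $\{q_{i-1},p_i,q_i,p_{i+1}\}$ lies in $K_i$ for every $i$. These are the binary monomials contained in $F$.

Call $E_i$ \emph{long} if its site $(3,1)$ or its site $(1,3)$ has size one. Put $\ell_i=1$ in that case and $\ell_i=0$ otherwise, and let $\ell=\sum\ell_i$.

\begin{lemma}\label{lem:count}
Suppose that each $E_i$ is regular or exceptional. There are integers $\nu_i\ge0$, with sum $\nu$, such that
\[
\dim F\le1+|K|+\ell+\nu
\]
and the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $E_i$ is regular, then $n_i\ge1+\ell_i+\nu_i$. If it is exceptional, then $\ell_i=\nu_i=0$.
\item $\nu_i\le\ell_{i-1}+\ell_{i+1}$ unless $\ell_{i-1}=\ell_{i+1}=1$.
\item $\nu\le3$, and $\nu\le\ell$ if $\ell\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the sizes add up to $8$, nonscalar diagonal matrices occur only at the sites $(1,1)$, $(1,2)$ and $(2,1)$. Matrices that are not upper triangular occur only at $(1,1)$. The matrix $\ee_{22}$ also occurs only at $(1,1)$, since otherwise the array would consist of two sites of type $4m$. We consider the weight spaces of $F$ according to the number of diagonal pairs.

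\emph{Three diagonal pairs.} Let $\phi(i,j,k)$ be the coefficient of $x_{ij}\otimes y_{jk}\otimes z_{ki}$. It is independent of $j$ when $k\ge i$, of $k$ when $i\ge j$, and of $i$ when $j\ge k$. Every triple satisfies one of these inequalities. If $k\ge i$, say, then $\phi(i,j,k)=\phi(i,i,k)=\phi(i,i,i)$. Also $\phi(1,1,1)=\phi(1,1,i)=\phi(1,i,i)=\phi(i,i,i)$. So this weight space is spanned by $\MM$.

\emph{Exactly two diagonal pairs.} Say the first pair is not diagonal. The coefficients form an array $\phi(q_3,p_2)$ supported on the sites of $E_1$ of positive size. Its first row is a second fiber with $p_3=3$, so it is constant. Likewise its first column is constant. By (R2), which also holds for exceptional spaces, both vanish and only $\phi(2,2)$ can be nonzero. But then $\ee_{22}\in\fg^2_{q_1,2}$, which is impossible. So these weight spaces are zero.

\emph{At most one diagonal pair.} Each such weight space of $A\otimes B\otimes C$ contains at most one binary monomial. So the total dimension of these weight spaces of $F$ is at most $|K|$ plus the number of nonbinary monomials occurring in their elements.

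Consider such a nonbinary monomial. By symmetry assume $p_2=3$. If the first pair were diagonal, the first fiber would be a multiple of $\Id$. Then a monomial with $q_1=3$ and the same second pair would also occur. That pair is a matrix unit below the diagonal, and it would lie in $\fg^2_{3,p_3}$, which is impossible. Hence the first pair is not diagonal. It follows that $E_1$ is long at the site $(1,3)$ and that $q_3=p_1=q_1=1$. There are four possibilities for $(q_2,p_3)$.
\begin{itemize}
\item $(1,1)$. This gives one monomial for each long space, and accounts for the term $\ell$.
\item $(1,2)$. The second fiber is diagonal. It is not scalar, since otherwise $q_2=3$ would occur and $\ee_{23}$ would lie in $\fg^3_{31}$. So $\fg^2_{12}$ contains a nonscalar diagonal matrix.
\item $(2,1)$. Then $\ee_{32}\in\fg^2_{11}$.
\item $(3,1)$. Then $\ee_{31}\in\fg^2_{11}$, so $\fg^2_{11}=\mathfrak{gl}_3$. By mirror symmetry $E_3$ is long too.
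\end{itemize}
In the last three cases we charge the monomial to $E_2$. Let $\nu_i$ be the total number of monomials charged to $E_i$.

The matrices exhibited for distinct charges, the matrix in (R1), and the matrix $\ee_{13}$ at a long site are linearly independent modulo the binary monomials and the identity matrices. This proves (a).

The second and third cases cannot both occur. Indeed, $\fg^2_{11}$ would then have size five and diagonal part $\langle\Id,\ee_{22}-\ee_{33}\rangle$, and it would contain a space of type $3a$ or $3b$. So each long space causes at most one charge, apart from the fourth case. The fourth case occurs at most once, and only if $\ell=2$. This proves (b) and (c).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:111}}

Call a face of $K_i$ a \emph{cross face} if it meets both $\{q_{i-1},p_i\}$ and $\{q_i,p_{i+1}\}$, that is, if it involves both factors. Let $c_i$ be the number of cross faces.

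Suppose that $E_i$ is regular. Then $K_i$ has at most six nonempty faces, so it is a graph. Three cross edges would require four vertices, so $c_i\le2$.

If $E_i$ is also long, then $c_i\le1$. To see this, take $i=1$ and let $(3,1)$ be the long site, so that $q_3$ is a vertex. There are at most five nonempty faces. If $c_1=2$, they are three vertices and two cross edges, and $n_1=2$. The vertex set is $\{q_3,p_1,q_1\}$, $\{q_3,p_1,p_2\}$ or $\{q_3,q_1,p_2\}$. These give exactly the three arrays excluded in (R3).

\emph{Assume first that all three spaces are regular.} A nonempty face of $K$ that involves a single factor lies in two of the $K_i$. A face that involves exactly two factors is a cross edge of one $K_i$. Let $\theta$ be the number of faces that involve all three factors. Then
\[
|K|\le1+\sum_i\frac{7-n_i+c_i}{2}+\theta.
\]
The faces counted by $\theta$ are triangles of cross edges, so $\theta^2\le c_1c_2c_3$ by the Loomis--Whitney inequality. Hence $\theta\le2$, and $\theta\le1$ if $\ell\ge2$. We have $\sum c_i\le6-\ell$ and $\sum n_i\ge3+\ell+\nu$, so Lemma~\ref{lem:count} gives
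\[
\dim F\le14+\theta+\frac{\nu}{2}.
\]
If $\ell\le1$, then $\theta\le2$ and $\nu\le1$. If $\ell\ge2$, then $\theta\le1$ and $\nu\le3$. In both cases $\dim F<17$, a contradiction.

\emph{So some $E_i$ is exceptional.} Its complex $K_i$ is a full simplex on three vertices. Two of them belong to the same factor, which we call the \emph{main factor} of $E_i$. We claim that the other space involving this factor is exceptional as well.

By symmetry let $i=1$ and let the main factor be $A$. Then $q_1$ is not a vertex of $K$. A face of $K$ is thus a face of $K_3$, possibly with $p_2$ added, and $|K|\le2|K_3|$. Suppose that $E_3$ is regular. Then $|K|\le14-2\ell_3-2\nu_3$. Since $\ell_1=\nu_1=0$ and $\nu_2\le\ell_3$, we get
\[
\dim F\le1+(14-2\ell_3-2\nu_3)+(\ell_2+\ell_3)+(\ell_3+\nu_3)\le16.
\]
This proves the claim.

If no two exceptional spaces have the same main factor, the claim shows that all three spaces are exceptional and that their sites all have the same type. Then $K$ has only three vertices and $\dim F\le9$. So two exceptional spaces have the same main factor. After a cyclic permutation this factor is $A$, which gives \eqref{eq:special}.\qed

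\begin{remark}
The $(111)$ test does not exclude \eqref{eq:special}. If $\fg^2_{11}=\mathfrak{gl}_3$, then $F$ contains the $17$-dimensional space $\langle\MM\rangle\oplus(A_0\otimes B_0\otimes C_0)$.
\end{remark}

\section{Application of the Clifford test}\label{s:final}

In this section we state the new test and use it to finish the proof. The test itself is proved in Section~\ref{s:proof}.

View $q\in S^2A^\vee$ as a symmetric bilinear form, possibly degenerate. Its Clifford algebra $\Cl=\Cl(q)$ is generated by $A$ with the relations $vv'+v'v=q(v,v')$, and has dimension $2^{\dim A}$. The \emph{density} of a vector space is its dimension divided by $\dim\Cl$. A tensor $a\otimes b\in A\otimes B$ acts from $B^\vee\otimes\Cl$ to $\Cl$ by $\beta\otimes s\mapsto\beta(b)\,as$, and we extend this linearly to $A\otimes B$.

\begin{proposition}[Clifford test]\label{prop:clifford}
Let $A,B,C$ have arbitrary dimensions, let $[I]\in\Slip_{r,X}$ and let $q\in I_{200}$. Then the common kernel of the elements of $I_{110}^\perp$ on $B^\vee\otimes\Cl(q)$ has density at least $\dim B-r/2$.
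\end{proposition}

We return to $\MM$. Put $\xi_{si}=x_{4-s,i}$ and name the entries as follows:
\[
\Xi=(\xi_{si})=\begin{pmatrix}a&b&c\\d&e&f\\g&h&w\end{pmatrix},\qquad A_0=\langle a,b,d,e\rangle.
\]
Let $k(q)$ be the density of the space of solutions $(s_1,s_2,s_3)\in\Cl^3$ of
\begin{align}
as_1+bs_2+cs_3&=0,\label{r1}\\
ds_1+es_2+fs_3&=0,\label{r2}\\
gs_1+hs_2+ws_3&=0.\label{r3}
\end{align}
Let $k_0(q)$ be the density of the space of solutions that also satisfy $A_0s_3=0$. If $E_1$ is as in \eqref{eq:special}, the kernel in Proposition~\ref{prop:clifford} splits according to the second index of $y$. For $r=17$ the test therefore reads
\begin{equation}\label{eq:half}
2k_0(q)+k(q)\ge\tfrac12\qquad\text{for all }q\in I_{200}.
\end{equation}

\subsection{Seven quadrics}

Write $A=U\otimes V$ according to the two indices of $\xi_{si}$. We only use forms in the summand $S^2U^\vee\otimes S^2V^\vee$ of $S^2A^\vee$. For these, $q(\xi_{si},\xi_{s'i'})$ depends only on the pair of multisets $(ss',ii')$, which we call a \emph{weight}.

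Let $[\alpha\beta]$ denote the weight whose first component is the $\alpha$-th of $13,23,33$ and whose second component is the $\beta$-th of $11,12,22$. Let $[\alpha\beta]'$ be this weight with its components exchanged, and let $\star=(13,13)$. The value of $q$ at $\star$ is $q(a,w)=q(c,g)$. The other values we need are these.
\[
\begin{array}{c|cccccc}
\alpha\beta&31&32&33&22&23&13\\\hline
{[\alpha\beta]}&q(g,g)&q(g,h)&q(h,h)&q(d,h)=q(e,g)&q(e,h)&q(b,h)\\
{[\alpha\beta]'}&q(c,c)&q(c,f)&q(f,f)&q(b,f)=q(c,e)&q(e,f)&q(d,f)
\end{array}
\]

\begin{lemma}\label{lem:seven}
In each of the following cases there is a form $q$, supported on the listed weights, that satisfies the stated bound.
\[
\begin{array}{lll}
(1)&[31],\ [22],\ [33]&k_0(q)\le3/32\\
(2)&[31],\ [23]&k_0(q)\le1/8\\
(3)&[22],\ [13],\ \star&k_0(q)\le1/8\\
(4)&[31],\ [13],\ [33]'&k(q)\le1/4\\
(5)&[31],\ [22]',\ [33]'&k(q)\le1/4\\
(6)&[31],\ [22],\ [31]'&k(q)\le1/4\\
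(7)&[32],\ [23],\ [32]',\ [23]',\ \star\quad&k(q)\le7/32
\end{array}
\]
\end{lemma}

\begin{proof}
In each case we list the nonzero squares $v^2=q(v,v)/2$ and the nonzero pairings of distinct entries. All other pairs of entries anticommute. We use three standard facts.
\begin{itemize}
\item The common kernel of $j$ linearly independent, pairwise orthogonal, isotropic vectors has density $2^{-j}$. This holds because $\Cl$ is free over the exterior algebra they generate.
\item If $v,v'$ are isotropic and $q(v,v')=1$, then $vv'$ is an idempotent with the same kernel as $v'$, and $\ker v\cap\ker v'=0$.
\item Replacing by zero some entries of $\Xi$ that lie in the radical of $q$ cannot decrease the dimension of the kernel. This follows by semicontinuity, since rescaling such entries is an automorphism of $\Cl$.
\end{itemize}

\smallskip
\noindent(1) Take $g^2=h^2=1$ and $q(d,h)=q(e,g)=1$. Then $N=dh$ is an idempotent commuting with all entries except $d$ and $h$, and $Ns_3=s_3$. Equation \eqref{r3} determines $s_1=-g(hs_2+ws_3)$. Since $as_3=ds_3=0$, the other equations become
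\[
(b-agh)s_2+cs_3=0,\qquad(e+Ng)s_2+fs_3=0.
\]
Put $s'=(1-N)s_2$. As $(e+g)^2=2$, the second equation gives $es'=0$ and $Ns_2=-\frac12(e+g)fs_3$. The latter is killed by $a$ and $b$, so the first equation reads
\[
bs'-aghs'+cs_3=0.
\]
Multiplying by $e$ gives $ahs'=0$, hence $as'=0$. Multiplying by $N$ now gives $cs_3=0$, hence $bs'=0$. So the solution is determined by $s_3$, which is killed by $a,b,c,d,e$, and by $hs'$, which is killed by $a,b,d,e$. Therefore $k_0\le\frac1{32}+\frac1{16}$.

\smallskip
\noindent(2) Take $g^2=1$ and $q(e,h)=1$. The possible $s_3$ have density at most $1/16$. If $s_3=0$, then $s_1=-ghs_2$, and $s_2$ is killed by $D=e-dgh$ and $D'=b-agh$. We have $D^2=-dg$ and $DD'+D'D=-ag$. So $s_2$ is killed by $d$ and $a$, and then by $e$ and $b$. Therefore $k_0\le\frac1{16}+\frac1{16}$.

\smallskip
\noindent(3) Take $q(a,w)=q(c,g)=q(b,h)=q(d,h)=q(e,g)=1$. Multiplying \eqref{r1} by $a$ gives $abs_2=0$. Adding $g$ times \eqref{r1} to $a$ times \eqref{r3} gives
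\begin{equation}\label{eq:three}
(gb+ah)s_2+(1+gc)s_3=0.
\end{equation}
Multiplying \eqref{eq:three} by $b$ gives $as_2=0$. Multiplying it by $g$ then gives $gs_3=0$. Since also $es_3=0$, we get $s_3=0$ and $gbs_2=0$.

Adding $g$ times \eqref{r2} to $d$ times \eqref{r3} gives $(ge+dh)s_2=0$. The two summands are commuting idempotents, so $es_2=hs_2=0$. Multiplying $gbs_2=0$ by $e$ gives $bs_2=0$, hence $s_2=0$. Finally $s_1$ is killed by $a,d,g$, so $k_0\le1/8$.

\smallskip
\noindent(4) Take $g^2=f^2=1$ and $q(b,h)=1$, and replace $c,d,e,w$ by zero. Then $s_3=0$, $s_1=-ghs_2$ and $(b-agh)s_2=0$. Since $(b-agh)^2=-ag$, the element $s_2$ is killed by $a$ and $b$.

\smallskip
\noindent(5) Take $g^2=f^2=1$ and $q(b,f)=q(c,e)=1$, and replace $a,d,h,w$ by zero. Then $s_1=0$. Adding $e$ times \eqref{r1} to $b$ times \eqref{r2} gives $(ec+bf)s_3=0$. The summands are commuting idempotents, so $cs_3=0$. Multiplying \eqref{r2} by $e$ gives $es_3=0$. Hence $s_3=0$, and $s_2$ is killed by $b$ and $e$.

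\smallskip
\noindent(6) Take $g^2=c^2=1$ and $q(d,h)=q(e,g)=1$, and replace $a,b,f,w$ by zero. Then $s_3=0$, $s_1=-ghs_2$ and $(e+Ng)s_2=0$, where $N=dh$. Since $(e+Ng)^2=2N$, the element $s_2$ is killed by $h$ and $e$.

\smallskip
\noindent(7) Take $q(a,w)=q(c,g)=q(e,f)=q(c,f)=q(e,h)=q(g,h)=1$. The vectors $b,d$ lie in the radical. Let $\Cl'$ be the subalgebra generated by the other seven entries, and let $\Xi'$ be $\Xi$ with $b,d$ replaced by zero. We first study the system
\begin{equation}\label{eq:inhom}
\Xi's=(0,\omega,0),\qquad\text{where }s\in(\Cl')^3,\ \omega\in\Cl',\ a\omega=g\omega=0.
\end{equation}
We claim that
\begin{enumerate}[label=(\roman*)]
\item if $\omega=0$, then $s_2=s_3=0$;
\item if $acs_2=0$, then $e\omega=0$.
\end{enumerate}
Use $\Cl'=\ker w\oplus a\ker w$ to write $s_j=\sigma_j+a\tau_j$ and $\omega=-a\tau$, with $\sigma_j,\tau_j,\tau\in\ker w$. Then $g\tau=0$, and \eqref{eq:inhom} becomes
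\begin{align*}
c\sigma_3&=0,&e\sigma_2+f\sigma_3&=0,&g\sigma_1+h\sigma_2+\tau_3&=0,\\
\sigma_1&=c\tau_3,&e\tau_2+f\tau_3&=\tau,&g\tau_1+h\tau_2&=0.
\end{align*}
The element $e\sigma_2=-f\sigma_3$ is killed by $e$ and $f$, so it is zero. Since also $c\sigma_3=0$, we get $\sigma_3=0$. In the same way $h\tau_2=0$. Moreover,
\begin{equation}\label{eq:key}
(1+gc)\tau_3=-h\sigma_2.
\end{equation}

Suppose that $\tau=0$. Then $e\tau_2=f\tau_3=0$, so $\tau_2=0$. By \eqref{eq:key} we have $h(1+gc)\tau_3=0$. Multiplying by $f$ gives $hg\tau_3=0$, so $g\tau_3=0$. Then $(1+gc)\tau_3=2\tau_3$, so $h\tau_3=0$ and $\tau_3=0$. Now $\sigma_2$ is killed by $h$ and $e$, so it vanishes. This proves (i).

Suppose instead that $acs_2=0$, that is, $c\sigma_2=0$. Multiplying \eqref{eq:key} by $c$ gives $2c\tau_3=0$, so $\tau_3=-h\sigma_2$. From $e\tau_2+f\tau_3=\tau$ and $g\tau=0$ we get $gef\tau_3=0$. Multiplying by $c$ gives $(ef+ge)\tau_3=0$. Since $e\sigma_2=0$, this says that $(h-f+g)\sigma_2=0$. But $(h-f+g)^2=1$, so $\sigma_2=\tau_3=0$ and $\tau=e\tau_2$. This proves (ii).

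By (i), the kernel of $\Xi'$ on $(\Cl')^3$ consists of the vectors $(\omega,0,0)$ with $a\omega=g\omega=0$. Its dimension is $\frac14\dim\Cl'$. Write a vector in the kernel of $\Xi$ as $s^0+bs^b+ds^d+bds^{bd}$, with all four coefficients in $(\Cl')^3$. Comparing coefficients gives $s^0=(\omega,0,0)$ and $\Xi's^d=(0,\omega,0)$. The coefficient of $bd$ in \eqref{r1} is
\[
as^{bd}_1+cs^{bd}_3+s^d_2=0,
\]
so $acs_2^d=0$. By (ii), $\omega$ is killed by $a,g,e$. Each of $s^b,s^d,s^{bd}$ is determined by the preceding coefficients up to $\ker\Xi'$. Since $\dim\Cl=4\dim\Cl'$, we obtain $k\le\frac14\big(\frac18+\frac34\big)=\frac7{32}$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:main}
$\brk(\MM)\ge18$.
\end{theorem}

\begin{proof}
Suppose that $\brk(\MM)\le17$, and let $I$ be a $\BB$-fixed ideal given by Theorem~\ref{thm:ba}. By Propositions~\ref{prop:110} and~\ref{prop:111} we may assume \eqref{eq:special}.

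By \eqref{eq:210} the space $(A\otimes E_1)\cap(S^2A\otimes B)$ has dimension $20$, so it equals $S^2A_0\otimes B_0$. Put $L=I_{200}^\perp$. The $17$-dimensional space $I_{210}^\perp$ also lies in $L\otimes B$, hence in $(L\cap S^2A_0)\otimes B_0$. Therefore $\dim(L\cap S^2A_0)\ge9$.

The projection of $L$ to the summand $S^2U\otimes S^2V$ of $S^2A$ is $\BB$-fixed, and all weight spaces of this summand are lines. Let $W$ be the set of weights of the projection that involve the index $3$. Since $\dim L=17$, we have $|W|\le8$. Put
\[
J=\{\alpha\beta\mid[\alpha\beta]\in W\},\qquad J'=\{\alpha\beta\mid[\alpha\beta]'\in W\}.
\]
These are Young diagrams in a $3\times3$ square. Neither contains $33$, as that would require nine cells. The mirror symmetry that exchanges $B$ and $C$ transposes $\Xi$ and preserves \eqref{eq:special}. So we may assume $|J|\le|J'|$.

Every form supported on those of the weights $[\alpha\beta]$, $[\alpha\beta]'$, $\star$ that are not in $W$ belongs to $I_{200}$. The functions $k$ and $k_0$ are upper semicontinuous. Hence a general $q\in I_{200}$ satisfies simultaneously all the bounds in Lemma~\ref{lem:seven} whose weights avoid $W$. We distinguish three cases.

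\emph{Case 1: $|J|\le2$.} Then $31,22,13\notin J$. Parts (1) and (4) give $2k_0+k\le7/16$.

\emph{Case 2: $|J|\ge3$ and $\star\in W$.} Then $|J|=3$ and $|J'|\le4$. Raising the weight $\star$ shows that $12$ belongs to both $J$ and $J'$. So $31,22\notin J$, and $J'$ omits at least one of $22$ and $31$. Part (1) and one of parts (5) and (6) give $2k_0+k\le7/16$.

\emph{Case 3: $|J|\ge3$ and $\star\notin W$.} Then $|J|\le4$ and $|J'|\le5$. Neither diagram contains $32$ or $23$, so part (7) applies. If $31\notin J$, then part (2) applies. If $31\in J$, then $22,13\notin J$ and part (3) applies. Hence $2k_0+k\le15/32$.

Each case contradicts \eqref{eq:half}.
\end{proof}

\section{Proof of the Clifford test}\label{s:proof}

\begin{proof}[Proof of Proposition~\ref{prop:clifford}]
First let $I$ be the ideal of $r$ distinct points $([a_j],[b_j],[c_j])$. Then $I_{110}^\perp$ is spanned by the tensors $a_j\otimes b_j$. As $q\in I_{200}$, we have $a_j^2=0$ in $\Cl(q)$, so left multiplication by $a_j$ has rank at most $\frac12\dim\Cl(q)$. The same bound holds for the map defined by $a_j\otimes b_j$. The common kernel of these $r$ maps therefore has density at least $\dim B-r/2$.

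The spaces $I_{200}$ and $I_{110}^\perp$ form vector bundles over $\Slip_{r,X}$. The pairs $(I,q)$ just considered are dense in the total space of the first bundle. Ordered squarefree monomials in a basis of $A$ form a basis of every $\Cl(q)$, and the structure constants in this basis are polynomials in $q$. Hence the maps
\[
B^\vee\otimes\Cl(q)\longrightarrow\mathrm{Hom}(I_{110}^\perp,\Cl(q))
\]
form a morphism of vector bundles on this total space. The dimension of its kernel is upper semicontinuous, so the bound holds for all pairs $(I,q)$.
\end{proof}

\end{document}
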